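\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bV}{\mathbf V}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\dt}{\partial_t}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

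\begin{document}

\title[Quasi-invariant measures for NLW]{Quasi-invariant Gaussian measures for
nonlinear wave equations: low regularity and the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Gaussian measures $\mu_s$ with Cameron-Martin space
$H^{s+1}\times H^s$ and their evolution under nonlinear wave equations on
$\T^d$. For $d\le3$, we prove quasi-invariance, for as long as solutions exist,
for every smooth nonlinearity and every $s>\frac d2-1$, that is, whenever the
random field is a function. For $d\ge4$ and polynomial nonlinearities, we show
that the transported measure is singular at every non-zero time. For the Wick
ordered cubic equation on $\T^2$, we extend quasi-invariance up to the blowup
time to $s>-\frac14$. The positive results follow from a relative entropy bound,
in which the symplectic structure of the linearized flow cancels the divergent
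part of a Gaussian Poincar\'e inequality.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General context}
It is a classical problem to decide which transformations preserve the null sets
of an infinite-dimensional Gaussian measure. Cameron and Martin \cite{CM} solved
it for translations, and Ramer \cite{Ra} gave a criterion for nonlinear maps
whose derivative is a Hilbert-Schmidt perturbation of the identity. Flows of
Hamiltonian PDEs usually fall outside this criterion. Tzvetkov \cite{Tz} showed
that one can nevertheless prove quasi-invariance for such flows by means of
modified energies.

For wave equations, the starting point is the work of Oh and Tzvetkov
\cite{OTz}. Using a renormalized energy, they proved that the measure $\mu_s$
defined below is quasi-invariant for the defocusing cubic wave and Klein-Gordon
equations on $\T^2$ when $s\ge2$ is an even integer. They also raised the
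questions of lower regularity, higher degree, and dimension three. Gunaratnam,
Oh, Tzvetkov, and Weber \cite{GOTW} treated the cubic equation on $\T^3$ for even
$s\ge4$. Sosoe, Trenberth, and Xian \cite{STX} obtained all $s>\frac52$, for
defocusing odd powers on $\T^2$ and for the cubic and quintic equations on
$\T^3$. Forlano and Tolomeo \cite[Section 1.2]{FT} observed that their estimates
for a damped stochastic equation give all $s>0$ for the cubic Klein-Gordon
equation on $\T^2$. At $s=0$, quasi-invariance for the Wick ordered equation on
$\T^2$ follows from the invariance of the Gibbs measure \cite{OTh}. To our
knowledge, these are the best results available.

Quasi-invariance is known to fail for dispersionless models \cite{STX} and, in a
range of regularities, for the Szeg\H{o} equation \cite{CT}. Recently, Coe
\cite{Coe} found a dimensional obstruction for energy-critical and supercritical
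nonlinear Schr\"odinger equations.

\subsection{Main results}
Let $\T^d=(\R/2\pi\Z)^d$, with normalized Lebesgue measure, and let
$f\in C^\infty(\R)$ be real-valued. We consider
\begin{equation}\label{NLW}
\dt^2u-\Delta u+f(u)=0,\qquad (u,\dt u)|_{t=0}=(u_0,v_0).
\end{equation}
The equations of \cite{OTz} correspond to $d=2$ and $f(u)=u^3$ or $f(u)=u+u^3$.
Set $J=\sqrt{1-\Delta}$ and $\cH^\sigma=H^\sigma\times H^{\sigma-1}$. Given
$s\in\R$, we identify the data $(u_0,v_0)$ with the complex distribution
\[
\xi=J^{s+1}u_0+iJ^sv_0=\sum_{n\in\Z^d}\xi_ne^{in\cdot x}.
\]
The measure $\mu_s$ is the one under which all the variables $\Re\xi_n$,
$\Im\xi_n$ are independent standard Gaussians. Formally, it is proportional to
$\exp(-\frac12\|(u_0,v_0)\|_{\cH^{s+1}}^2)\,du_0\,dv_0$. It is carried by
$\cH^\sigma$ exactly when
\[
\sigma<\alpha:=s+1-\tfrac d2 .
\]
Hence \eqref{NLW} makes sense without renormalization only for $s>\frac d2-1$.

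By a solution on $[0,t]$, we mean a continuous function on $[0,t]\times\T^d$
which satisfies the Duhamel formulation of \eqref{NLW}. Such a solution is
unique. Let $\cD_t\subset\cH^0$ be the set of data for which it exists, with the
obvious change for $t<0$. The solution map $\Phi(t):(u_0,v_0)\mapsto(u,\dt u)(t)$
is a bijection from $\cD_t$ to $\cD_{-t}$, with inverse $\Phi(-t)$.

\begin{theorem}\label{THM:1}
Let $d\le3$, $s>\frac d2-1$, and $f\in C^\infty(\R)$. Then $\mu_s(\cD_t)\to1$ as
$t\to0$ and, for every $t\in\R$, the measures $\Phi(t)_*(\mu_s|_{\cD_t})$ and
$\mu_s|_{\cD_{-t}}$ are equivalent.

If $f(u)=u^3$ or $f(u)=u+u^3$, then $\mu_s(\cD_t)=1$ for all $t$, so that $\mu_s$
is quasi-invariant under the global flow.
\end{theorem}

The restriction on the dimension is sharp.

\begin{theorem}\label{THM:2}
Let $d\ge4$, $s>\frac d2-1$, and let $f$ be a polynomial of degree at least two.
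Then, for every $t\ne0$, the measures $\Phi(t)_*(\mu_s|_{\cD_t})$ and $\mu_s$ are
mutually singular.
\end{theorem}

Lastly, we return to the cubic equation on $\T^2$ and pass to distributional
data. Let $\Pi_N$ be a smooth frequency cutoff at scale $N$, set
$\sigma_N=\E[(\Pi_Nu_0)^2]$, and consider the Wick ordered equation
\begin{equation}\label{Wick}
\dt^2u+(1-\Delta)u\,+:\!u^3\!:\,=0,\qquad
:\!u^3\!:\,=\lim_{N\to\infty}\big((\Pi_Nu)^3-3\sigma_N\Pi_Nu\big).
\end{equation}
Its solutions, and the corresponding sets $\cD_t$ and maps $\Phi(t)$, are defined
in Section~\ref{SEC:Wick}.

\begin{theorem}\label{THM:3}
Let $d=2$ and $-\frac14<s\le0$. Then, for \eqref{Wick}, we have
$\mu_s(\cD_t)\to1$ as $t\to0$ and, for every $t\in\R$, the measures
$\Phi(t)_*(\mu_s|_{\cD_t})$ and $\mu_s|_{\cD_{-t}}$ are equivalent.
\end{theorem}

\subsection{Remarks \& comments}
Theorem \ref{THM:1} lowers the threshold from $\frac52$ to $\frac12$ on $\T^3$,
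and from $\frac52$ to $0$ for higher powers on $\T^2$. It imposes no condition on
the sign or the growth of $f$. Together, Theorems \ref{THM:1} and \ref{THM:2}
decide the question for polynomial nonlinearities in all dimensions and at all
regularities for which \eqref{NLW} needs no renormalization. Theorem \ref{THM:3}
appears to be the first such result for \eqref{Wick} with data rougher than those
of the Gibbs measure.

A formulation in terms of $\cD_t$ is necessary for general $f$, since solutions
may blow up; compare \cite[Theorem 2]{STX}. We do not prove global existence
beyond the cubic case of Theorem \ref{THM:1}. In particular, we do not prove it
for \eqref{Wick}. In Theorem \ref{THM:2}, the classical local theory gives
$\mu_s(\cD_t)\to1$ as $t\to0$ when $s>d-1$. For smaller $s$, the theorem applies
to whatever continuous solutions exist. We expect the exponent $-\frac14$ in
Theorem \ref{THM:3} to be optimal, because the series in \eqref{series} diverges
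at this value, but we have no proof of singularity for $s\le-\frac14$.

\subsection{The entropy estimate}\label{SUB:ent}
Set $g(u)=f(u)-u$. Then \eqref{NLW} reads
\begin{equation}\label{Duh}
u=z-\cI g(u),\qquad z(t)=J^{-s-1}\Re(e^{-itJ}\xi),\qquad
\cI h(t)=\int_0^t\frac{\sin((t-\tau)J)}{J}h(\tau)\,d\tau .
\end{equation}
Let $\Phi_N(t)$ be the flow of the truncated equation
\begin{equation}\label{trunc}
\dt^2u+J^2u+\Pi_Ng(\Pi_Nu)=0 .
\end{equation}
Write $\phi_n(\tau,x)=e^{i(n\cdot x-\tau\jb n)}$ and
$(a,b)_t=\int_0^t\int_{\T^d}a\bar b\,dx\,d\tau$. In the variable $\xi$, we have
\begin{equation}\label{F}
\Phi_N(t)\xi=e^{-itJ}(\xi+F),\qquad
F_n=-i\jb n^s\big(\Pi_Ng(\Pi_Nu),\phi_n\big)_t .
\end{equation}
The flow $\Phi_N(t)$ is Hamiltonian on finitely many modes and rotates the
others. By Liouville's theorem, for every Borel set $G$,
\begin{equation}\label{cov}
\mu_s(\Phi_N(t)G)=\int_Ge^{-W_N}d\mu_s,\qquad
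W_N=\sum_n\Big(\Re(\bar\xi_nF_n)+\tfrac12|F_n|^2\Big).
\end{equation}
Thus $\E[W_N]$ is the relative entropy of $\Phi_N(t)_*\mu_s$ with respect to
$\mu_s$. The main step of the paper is the following bound.

\begin{theorem}\label{THM:ent}
Let $d\le3$ and $s>\frac d2-1$. Suppose that all the derivatives $g',g'',\dots$
are bounded. Then $\sup_N\E[W_N]<\infty$ for every $t$.
\end{theorem}

In general, the two terms in $W_N$ diverge separately. Gaussian integration by
parts turns the first into the trace of the linearized flow, and the symplectic
structure expresses this trace, up to a convergent term, as \emph{minus} a
squared Hilbert-Schmidt norm. The Poincar\'e inequality, applied in the high
frequencies only, bounds the second term by a weighted version of the same
squared norm. What remains after the cancellation is controlled by counting
lattice points. No weighted measure or exponential moment is needed. The
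restriction on $g$ is then removed by modifying $g$ outside the range of the
solution.

\subsection{Organization of the paper}
Section \ref{SEC:WP} contains the Cauchy theory and a criterion for absolute
continuity. In Section \ref{SEC:lin}, we study the linearized dynamics. Theorems
\ref{THM:ent} and \ref{THM:1} are proved in Section \ref{SEC:ent}, Theorem
\ref{THM:2} in Section \ref{SEC:sing}, and Theorem \ref{THM:3} in Section
\ref{SEC:Wick}.

\subsection{Notation}
We write $\jb n=(1+|n|^2)^{1/2}$ and $e_n=e^{in\cdot x}$. The letters $K,M,N$
denote dyadic numbers $\ge1$, and $P_M$ is the projection onto the frequencies in
$\Delta_M=\{M\le\jb n<2M\}$. The operator $\Pi=\Pi_N$ has symbol $\rho(n/N)$,
where $\rho\in C_c^\infty(\R^d;[0,1])$ is radial and equals $1$ on the unit ball.
It is bounded on $L^\infty$, uniformly in $N$. We denote by $\fS_p$ the Schatten
classes on $L^2(\T^d)$, by $C^b$ the Besov space $B^b_{\infty,\infty}$, and by
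$\E$ the expectation under $\mu_s$. By time reversal, it suffices to consider
$t>0$. We fix such a $t$, and space-time norms are taken over $[0,t]$. Constants
may depend on $t,s,d,g$, and on fixed parameters, but never on $N$.

\section{Well-posedness and approximation}\label{SEC:WP}

When $\alpha>0$, Kolmogorov's criterion shows that $z$ is almost surely
continuous, and that $\|z\|_{L^\infty_{t,x}}$ has finite moments of all orders.
For $d\le3$, the wave propagator has a non-negative kernel of mass $\tau$ at time
$\tau$. Treating the mass term by Gronwall's inequality, we obtain
\begin{equation}\label{Linf}
\|J^{-1}\sin(\tau J)h\|_{L^\infty}\le\sinh(\tau)\|h\|_{L^\infty},
\qquad \tau\ge0,\ d\le3 .
\end{equation}

\begin{lemma}\label{LEM:LWP}
Let $d\le3$ and let $z$ be continuous. Then \eqref{Duh} has a continuous solution
on some time interval, which extends as long as it stays bounded. If
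$f(u)=u^3+cu$ with $c\in\R$, the solution is global.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{Linf} by a contraction argument. For the
second, we combine the energy estimate of Burq and Tzvetkov \cite{BT} with
J\"orgens' argument \cite{Jo}. By adding dummy variables, we may take $d=3$.
Suppose that $u$ exists on $[0,T)$, $T<\infty$. Then $w=u-z$ has zero data and
satisfies $\dt^2w-\Delta w+w^3=h$, with $|h|\le C(1+w^2)$. The energy
$\mathcal E=\int\frac12|\nabla_{t,x}w|^2+\frac14w^4$ obeys
$\mathcal E'\le C(1+\mathcal E)$. Hence $\mathcal E$ and $\|h\|_{L^2}$ are
bounded on $[0,T)$, and the energy flux identity on backward light cones gives
\[
\int_{|y|\le\tau}w^4(\tau-|y|,x+y)\,dy\le C .
\]
Let $m(\tau)=\sup_{[0,\tau]\times\T^3}|w|$, with $m(\tau)=0$ for $\tau<0$. By
Kirchhoff's formula,
\[
|w(\tau,x)|\le C\int_{|y|\le\tau}\big(1+|w|^3\big)(\tau-|y|,x+y)\,\frac{dy}{|y|}.
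\]
Splitting at $|y|=r$ and using Cauchy-Schwarz on $\{|y|\le r\}$, we get
$m(\tau)\le C+Cr^{1/2}m(\tau)+Cm(\tau-r)^3$. For $r$ small, this bounds $m$ on
$[0,T)$.
\end{proof}

\begin{lemma}\label{LEM:Lip}
Let $d\ge1$ and let $g$ be globally Lipschitz. Then \eqref{Duh} defines a
continuous global flow $\Phi^g(t)$ on $\cH^0$, and $\Phi_N(t)\to\Phi^g(t)$
pointwise on $\cH^0$. The solutions of \eqref{trunc} satisfy
$\|u-z\|_{L^\infty_tH^1}\les1+\|z\|_{L^\infty_tL^2}$.
\end{lemma}

\begin{proof}
The map $u\mapsto g(u)$ is Lipschitz on $L^2$, the operator $\cI$ maps $L^1_tL^2$
to $C_tH^1\cap C^1_tL^2$, and $\Pi_N\to\mathrm{Id}$ strongly. All the claims
follow by Picard iteration and Gronwall's inequality.
\end{proof}

Given a smooth $g$ and $R\in\mathbb N$, choose $g_R\in C_c^\infty(\R)$ equal to
$g$ on $[-R-1,R+1]$. Let $\cD_{t,R}$ be the Borel set of data whose solution with
nonlinearity $g_R$ is continuous and bounded by $R$ on $[0,t]\times\T^d$. Then
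\begin{equation}\label{loc}
\cD_t=\bigcup_R\cD_{t,R},\qquad \Phi(t)=\Phi^{g_R}(t)\ \text{ on }\cD_{t,R}.
\end{equation}

The next criterion is a soft consequence of \eqref{cov}. Explicit densities of
this kind were exploited in \cite{DT,CT}.

\begin{lemma}\label{LEM:crit}
Let $G$ be a Borel set on which $\Phi_N(t)$ converges pointwise to a map $\Psi$.
Suppose that $\chi_N:\xi\mapsto[0,1]$ are measurable functions such that each
$\xi\in G$ satisfies $\chi_N(\xi)=1$ for large $N$, and such that
$\sup_N\E[\chi_N^2W_N]<\infty$. Then $\Psi_*(\mu_s|_G)\ll\mu_s$.
\end{lemma}

\begin{proof}
By \eqref{cov}, $\E[W_N^-]\le\E[e^{-W_N}]=1$. Hence $\E[\chi_N^2W_N^+]\le C$. For
an open set $O$ and $\lambda>0$, Fatou's lemma, Markov's inequality, and
\eqref{cov} give
\[
\mu_s(G\cap\Psi^{-1}O)
\le\liminf_{N\to\infty}\mu_s\big(\chi_N=1,\ \Phi_N(t)\xi\in O\big)
\le e^\lambda\mu_s(O)+C/\lambda .
\]
The conclusion follows from the outer regularity of $\mu_s$.
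\end{proof}

\section{The linearized dynamics}\label{SEC:lin}

This section is deterministic. We assume that $s>-\frac12$.

\subsection{The symplectic identity}
Let $u$ solve \eqref{trunc}. Set $V=g'(\Pi u)$, and let $\bV$ be the self-adjoint
operator $\Pi V\Pi$. For $m\in\Z^d$, let $\psi_m$ solve
$\psi_m=\phi_m-\cI\bV\psi_m$, and define
\begin{equation}\label{AB}
A_{nm}=\frac{(\bV\psi_m,\phi_n)_t}{2i\sqrt{\jb n\jb m}},\qquad
B_{nm}=\frac{(\bV\bar\psi_m,\phi_n)_t}{2i\sqrt{\jb n\jb m}} .
\end{equation}
Only finitely many of these numbers are non-zero. We use Wirtinger derivatives in
$\xi_m$. Since $z=\frac12\sum_m\jb m^{-s-1}(\xi_m\phi_m+\bar\xi_m\bar\phi_m)$, we
have $\partial u/\partial\xi_m=\frac12\jb m^{-s-1}\psi_m$. Therefore
\begin{equation}\label{DF}
\frac{\partial F_n}{\partial\xi_m}=\Big(\frac{\jb n}{\jb m}\Big)^{s+\frac12}A_{nm},
\qquad
\frac{\partial F_n}{\partial\bar\xi_m}=\Big(\frac{\jb n}{\jb m}\Big)^{s+\frac12}B_{nm}.
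\end{equation}
The following lemma is the usual relation between the coefficients of a
Bogoliubov transformation. The Hilbert-Schmidt bound on $B$ that we prove
afterwards is the condition in Shale's theorem \cite{Sh}.

\begin{lemma}\label{LEM:symp}
For every $m$, we have $2\Re A_{mm}=\sum_n\big(|B_{nm}|^2-|A_{nm}|^2\big)$.
\end{lemma}

\begin{proof}
Set $b^\pm=J^{1/2}\psi_m\pm iJ^{-1/2}\dt\psi_m$. Since
$\dt^2\psi_m+(J^2+\bV)\psi_m=0$, the quantity
\[
\|b^+\|_{L^2}^2-\|b^-\|_{L^2}^2=-4\Im\int\bar\psi_m\,\dt\psi_m
\]
is conserved. At time $0$, we have $b^+=2\jb m^{1/2}e_m$ and $b^-=0$. By
Duhamel's formula, the $n$th Fourier coefficients of $e^{itJ}b^+(t)$ and of
$e^{itJ}\overline{b^-(t)}$ are $2\jb m^{1/2}(\delta_{nm}+A_{nm})$ and
$2\jb m^{1/2}B_{nm}$, respectively. Hence
$\sum_n(|\delta_{nm}+A_{nm}|^2-|B_{nm}|^2)=1$.
\end{proof}

\subsection{The cancellation}
Let $0<\eps<\frac18$, and fix $\theta\in(0,1)$ with $(1-\theta)(2s+1)\le\eps$.
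Set
\[
L_n=\tfrac12\jb n^\theta,\qquad
\omega_{nm}=\Big(\frac{\jb n}{\jb m}\Big)^{2s+1}\mathbf 1_{\{\jb m\ge L_n\}} .
\]
The quantities that we need to bound are
\begin{align*}
\cQ&=\sum_{n,m}\Big((\omega_{nm}-1)|A_{nm}|^2+(\omega_{nm}+1)|B_{nm}|^2\Big),\\
D_M^2&=\sum_{n\in\Delta_M}\sum_m\omega_{nm}\big(|A_{nm}|^2+|B_{nm}|^2\big).
\end{align*}
Write $\widetilde V(k,\lambda)=\int_0^t\int_{\T^d}Ve^{i(\lambda\tau-k\cdot x)}dx\,d\tau$.
For $0<\beta\le2$, define a seminorm, non-increasing in $\beta$, by
\[
[V]_\beta^2=\sum_{n,m}\frac{\jb{n-m}^{\beta+2\eps}\,
|\widetilde V(n-m,\jb n-\jb m)|^2}{(\jb n+\jb m)^\beta\jb n\jb m}
+\sum_{n,m}\frac{\jb{n+m}^{2\eps}\,|\widetilde V(n+m,\jb n+\jb m)|^2}{\jb n\jb m}.
\]
Finally, set
$\kappa=\int_0^t\|J^{-\frac12+\eps}V(\tau)J^{-\frac12}\|_{\fS_4}\,d\tau$.

\begin{proposition}\label{PROP:Q}
For $0<\beta\le2$, we have
\[
\cQ\le C\big([V]_\beta^2+\kappa^4e^{2\kappa}\big),\qquad
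D_M^2\les M^{\eps+\beta}\big([V]_\beta^2+\kappa^4e^{2\kappa}\big).
\]
\end{proposition}

\begin{proof}
Write $A=A^0+A^1$ and $B=B^0+B^1$, where $A^0$ and $B^0$ are obtained by
replacing $\psi_m$ with $\phi_m$ in \eqref{AB}. Then
\begin{equation}\label{A0}
|A^0_{nm}|\le\frac{|\widetilde V(n-m,\jb n-\jb m)|}{\sqrt{\jb n\jb m}},\qquad
|B^0_{nm}|\le\frac{|\widetilde V(n+m,\jb n+\jb m)|}{\sqrt{\jb n\jb m}},
\end{equation}
and $|A^0_{nm}|=|A^0_{mn}|$, because $\bV$ is self-adjoint.

We first bound the remainders. Let $T(\tau)=J^{-1/2}\bV(\tau)J^{-1/2}$, and
define a linear operator by $U(\tau)e_m=\jb m^{-1/2}J^{1/2}\psi_m(\tau)$. Then
\[
U(\tau)=e^{-i\tau J}-\int_0^\tau\sin((\tau-\tau')J)\,T(\tau')U(\tau')\,d\tau',
\]
so that $\|U(\tau)\|_{L^2\to L^2}\le e^\kappa$. The numbers $A^1_{nm}$ are the
matrix entries of
\[
\frac i2\int_0^t\int_0^\tau e^{i\tau J}\,T(\tau)\sin((\tau-\tau')J)\,
T(\tau')U(\tau')\,d\tau'd\tau .
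\]
The same formula holds for $B^1$ if $\psi_m$ is replaced by $\bar\psi_m$ in the
definition of $U$, which does not change its norm. By H\"older's inequality for
Schatten classes,
\begin{equation}\label{A1}
\sum_{n,m}\jb n^{2\eps}\big(|A^1_{nm}|^2+|B^1_{nm}|^2\big)\les\kappa^4e^{2\kappa}.
\end{equation}

We next examine the weights. The choice of $\theta$ gives
$\omega_{nm}\les\jb n^\eps$. Moreover, either $\jb n\le2\jb m$, in which case
$\omega_{nm}\les1$, or $\jb n\le2|n\pm m|$. Hence
$\omega_{nm}\les\jb{n\pm m}^\eps$ for both signs. We claim that
\begin{equation}\label{wt}
(\omega_{nm}-1)^2+|\omega_{nm}+\omega_{mn}-2|
\les\frac{\jb{n-m}^{2+2\eps}}{(\jb n+\jb m)^2}.
\end{equation}
If $|n-m|>\frac13(\jb n+\jb m)$, this follows from the previous bound. Otherwise,
$\frac12\le\jb n/\jb m\le2$, so both indicator functions equal $1$ and
$\omega_{mn}=1/\omega_{nm}$. Then \eqref{wt} follows from the mean value theorem
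and the identity $r+r^{-1}-2=(r-1)^2/r$.

Expanding $|A^0+A^1|^2$ and using the symmetry of $|A^0_{nm}|$, we obtain
\begin{align*}
\sum_{n,m}(\omega_{nm}-1)|A_{nm}|^2
&\le\sum_{n,m}\Big(\frac{\omega_{nm}+\omega_{mn}-2}2+(\omega_{nm}-1)^2\Big)|A^0_{nm}|^2\\
&\quad+\sum_{n,m}\big(1+|\omega_{nm}-1|\big)|A^1_{nm}|^2 .
\end{align*}
By \eqref{A0}, \eqref{A1}, and \eqref{wt}, this is
$O([V]_2^2+\kappa^4e^{2\kappa})$. The terms of $\cQ$ involving $B$ satisfy the
same bound, since $\omega_{nm}+1\les\min(\jb n,\jb{n+m})^\eps$. The estimate on
$D_M$ follows from \eqref{A0} and \eqref{A1}, because for $n\in\Delta_M$ we have
$\omega_{nm}\les M^\eps$ and $\jb n+\jb m\les M\jb{n-m}$.
\end{proof}

\subsection{Counting lattice points}
For $k\in\Z^d$ and $j\in\Z$, set
\[
c_\beta(k,j)=\sum_{\substack{n+m=k\\ \jb n-\jb m\in[j,j+1)}}
\frac{\jb k^\beta}{(\jb n+\jb m)^\beta\jb n\jb m}
+\sum_{\substack{n+m=k\\ \jb n+\jb m\in[j,j+1)}}\frac1{\jb n\jb m}.
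\]
Estimates like the following are familiar in the study of wave equations with
random data; see \cite{Br}.

\begin{lemma}\label{LEM:count}
\textup{(i)} If $d\le3$, then $c_2(k,j)\les1$ and $[V]_2\les\|V\|_{L^2_tH^\eps}$.

\textup{(ii)} If $d=2$ and $0<\beta\le2$, then
$c_\beta(k,j)\les\jb k^{-\frac12}\jb{|k|-|j|}^{-\frac12}$ and
$[V]_\beta\les\|V\|_{L^2_tH^{\eps-1/4}}$.
\end{lemma}

\begin{proof}
The bounds on $c_\beta(0,j)$ are immediate, so let $k\ne0$. For $y\in\R^d$, write
\[
r_1=|y|,\quad r_2=|k-y|,\quad p=r_1+r_2\ge|k|,\quad q=r_1-r_2\in[-|k|,|k|].
\]
On the unit cube centered at $n$, we have $r_1=\jb n+O(1)$ and $r_2=\jb m+O(1)$.
Hence
\[
c_\beta(k,j)\les\int_{|q-j|\le C}\Big(\frac{|k|}p\Big)^\beta\frac{dy}{r_1r_2}
+\int_{|p-j|\le C}\frac{dy}{r_1r_2}.
\]
In bipolar coordinates, the image of the measure $dy/(r_1r_2)$ is
\begin{equation}\label{bip}
\frac{\pi}{|k|}\,dp\,dq\quad(d=3),\qquad
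\frac{2\,dp\,dq}{\sqrt{p^2-|k|^2}\sqrt{|k|^2-q^2}}\quad(d=2).
\end{equation}
For $d=3$ and $\beta=2$, both integrals are $O(1)$. This also covers $d<3$, since
$\Z^d\subset\Z^3$. For $d=2$, integration in the unconstrained variable gives
$O(1)$, and integration in the constrained one gives
$O(|k|^{-1/2}\jb{|k|-|j|}^{-1/2})$.

Finally, we have
\[
[V]_\beta^2\le\sum_{k,j}\jb k^{2\eps}c_\beta(k,j)
\sup_{\lambda\in[j,j+1]}|\widetilde V(k,\lambda)|^2 .
\]
By Sobolev's inequality on $[j,j+1]$ and Plancherel's theorem, the sum over $j$
of the suprema is $O(\|\widehat V(\cdot,k)\|_{L^2_t}^2)$. This gives the bounds
on $[V]_\beta$.
\end{proof}

\section{Proof of Theorems \ref{THM:ent} and \ref{THM:1}}\label{SEC:ent}

\subsection{Two Gaussian estimates}
Let $\E_n$ be the conditional expectation given $\{\xi_m:\jb m<L_n\}$. Let
$\nabla_m$ be the gradient in $(\Re\xi_m,\Im\xi_m)$, so that
$|\nabla_mh|^2=2|\partial h/\partial\xi_m|^2+2|\partial h/\partial\bar\xi_m|^2$.
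The next lemma includes a cutoff $\chi$ for use in Section \ref{SEC:Wick}. In the
present section, $\chi=1$.

\begin{lemma}\label{LEM:Gauss}
Let $0\le\chi\le1$ be a smooth function of finitely many $\xi_m$. Suppose that
$F$, $\nabla F$, and $\nabla\chi$ have at most polynomial growth on the support
of $\chi$. Set
\[
R_M=\|P_MF\|_{L^2}\Big(\sum_{\jb m\ge M^\theta/2}|\nabla_m\chi|^2\Big)^{1/2}.
\]
Then
\[
\E[\chi^2W_N]\le\E[\chi^2\cQ]+\frac12\sum_n\E\big|\E_n[\chi F_n]\big|^2
+C\sum_M\E\big[R_M(1+R_M+D_M)\big].
\]
\end{lemma}

\begin{proof}
Gaussian integration by parts reads
$\E[\bar\xi_nh]=2\E[\partial h/\partial\xi_n]$. Together with \eqref{DF} and
Lemma \ref{LEM:symp}, it yields
\[
\sum_n\Re\E[\chi^2\bar\xi_nF_n]
\le\E\Big[\chi^2\sum_{n,m}\big(|B_{nm}|^2-|A_{nm}|^2\big)\Big]+C\sum_M\E[R_M].
\]
The Gaussian Poincar\'e inequality, in the variables $\xi_m$ with $\jb m\ge L_n$,
gives
\[
\E|\chi F_n|^2\le\E\big|\E_n[\chi F_n]\big|^2
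+\sum_{\jb m\ge L_n}\E|\chi\nabla_mF_n+F_n\nabla_m\chi|^2 .
\]
By \eqref{DF},
\[
\frac12\sum_{\jb m\ge L_n}|\nabla_mF_n|^2
=\sum_m\omega_{nm}\big(|A_{nm}|^2+|B_{nm}|^2\big).
\]
By Cauchy-Schwarz, the terms containing $\nabla\chi$ contribute
$O(\E[R_M^2+R_MD_M])$ to the sum over $n\in\Delta_M$. We conclude by adding the
two estimates.
\end{proof}

The conditional expectations are small because of translation invariance. Fix
$n\ne0$, and write $\xi=\eta+\zeta$, where $\eta$ consists of the modes with
$\jb m<L_n$. Choose a coordinate $j$ with $|n_j|\ge|n|/\sqrt d$. Let $\cT_y$
denote translation by $y\in\R$ along the $j$th axis. For a function $h$ of $\xi$,
write
\[
\partial^\ell h=\frac{d^\ell}{dy^\ell}h(\cT_y\eta+\zeta)\Big|_{y=0}.
\]
If $\chi$ is translation invariant, then $h=\chi F_n$ satisfies
$h(\cT_y\xi)=e^{in_jy}h(\xi)$. Since $\zeta$ and $\cT_y\zeta$ have the same law,
it follows that $\E_n[h(\cT_y\eta+\zeta)]=e^{in_jy}\E_n[h]$. Differentiating
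$\ell$ times, we obtain
\begin{equation}\label{transl}
\E\big|\E_n[\chi F_n]\big|^2\les\jb n^{-2\ell}\,\E\big|\partial^\ell(\chi F_n)\big|^2,
\qquad\ell\ge1 .
\end{equation}

\subsection{Proof of Theorem \ref{THM:ent}}
Fix $0<\eps<\min(\alpha,\frac18)$, and apply Lemma \ref{LEM:Gauss} with $\chi=1$.
Since $4-8\eps>3$, we have $J^{-\frac12+\eps}\in\fS_8$, and so
$\kappa\les\|V\|_{L^\infty_{t,x}}\les1$. Since $g'$ is bounded and Lipschitz,
Lemma \ref{LEM:Lip} gives
\[
\|V\|_{L^\infty_tH^\eps}\les1+\|u\|_{L^\infty_tH^\eps}
\les1+\|J^{-s-1}\xi\|_{H^\eps}.
\]
The right-hand side is square integrable, because $\eps<\alpha$. By Proposition
\ref{PROP:Q} and Lemma \ref{LEM:count}\,(i), we conclude that $\E[\cQ]\le C$.

It remains to bound $\sum_n\E|\E_n[F_n]|^2$. The term $n=0$ is bounded by Lemma
\ref{LEM:Lip}. For $n\ne0$, let $z_\eta=\E_n[z]$ be the linear solution with data
$\eta$, and set $\Lambda=L_n(1+\|z_\eta\|_{L^\infty_{t,x}})$. By Bernstein's
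inequality, $\|\partial^\ell z\|_{L^\infty_{t,x}}\le\Lambda^\ell$ for $\ell\ge1$.
Differentiating \eqref{trunc}, we get
\[
\partial^\ell u=\partial^\ell z-\cI\bV\partial^\ell u-\cI\Pi h_\ell .
\]
Here $h_\ell$ is a linear combination of terms
$g^{(r)}(\Pi u)\prod_{i=1}^r\Pi\partial^{\ell_i}u$ with $r\ge2$, $\ell_i\ge1$,
and $\sum\ell_i=\ell$. By \eqref{Linf}, Gronwall's inequality, and induction,
$\|\partial^\ell u\|_{L^\infty_{t,x}}\les\Lambda^\ell$. Hence
$|\partial^\ell F_n|\les\jb n^s\Lambda^\ell$. By Jensen's inequality, the moments
of $\|z_\eta\|_{L^\infty_{t,x}}$ are bounded by those of
$\|z\|_{L^\infty_{t,x}}$. Thus \eqref{transl} gives
\[
\E|\E_n[F_n]|^2\les_\ell\jb n^{2s-2\ell(1-\theta)},
\]
which is summable for large $\ell$. \qed

\subsection{Proof of Theorem \ref{THM:1}}
The assertions on $\mu_s(\cD_t)$ follow from Lemma \ref{LEM:LWP}. Theorem
\ref{THM:ent} and Lemmas \ref{LEM:Lip} and \ref{LEM:crit} show that
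$\Phi^{g_R}(t)_*\mu_s\ll\mu_s$ for every $R$. By \eqref{loc},
\[
\Phi(t)_*(\mu_s|_{\cD_t})\ll\mu_s|_{\cD_{-t}} .
\]
The same holds with $t$ replaced by $-t$. Since $\Phi(-t)$ is the inverse of
$\Phi(t)$, this gives the reverse absolute continuity. \qed

\section{Singularity in dimensions four and higher}\label{SEC:sing}

Let $d\ge4$ and $\alpha>0$. Fix a non-zero function $a\in C_c^\infty((1,2))$ with
$a\ge0$, and set
\[
S_M(\xi)=M^{2-d}\sum_na\Big(\frac{\jb n}M\Big)\xi_n\xi_{-n},\qquad
c_a=\int_{\R^d}\frac{a(|y|)}{|y|^2}\,dy>0 .
\]
The real part of $S_M$ compares the potential and kinetic energies at frequency
$M$. The nonlinear flow creates an imbalance between them.

\begin{proposition}\label{PROP:S}
Let $f$ be smooth and $t>0$. For $\mu_s$-almost every $\xi\in\cD_t$,
\[
\lim_{M\to\infty}\big(S_M(\Phi(t)\xi)-S_M(e^{-itJ}\xi)\big)
=-c_a\int_{\T^d}g'(u(t))\,dx .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{THM:2}]
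Let $G$ be the set of data such that $u_0$ is bounded, $\int g'(u_0)\,dx\ne0$,
and the Ces\`aro means of $(S_{2^j}(\xi))_{j\ge1}$ tend to zero. The variables
$S_{2^j}$ are independent and centered, with variance $O(2^{j(4-d)})=O(1)$. By
the strong law of large numbers, the third condition holds almost surely. So does
the second, because $c\mapsto\int g'(u_0+c)\,dx$ is a non-constant polynomial,
and the mean of $u_0$ is a Gaussian variable independent of the other modes. Thus
$\mu_s(G)=1$.

As $e^{-itJ}$ preserves $\mu_s$, Proposition \ref{PROP:S} shows that, for almost
every $\xi\in\cD_t$, the Ces\`aro means of $S_{2^j}(\Phi(t)\xi)$ tend to
$-c_a\int g'(u(t))\,dx$. Hence $\Phi(t)\xi$ violates the second or the third
condition, and $\Phi(t)\xi\notin G$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:S}]
By \eqref{loc}, we may replace $g$ by $g_R$ and consider $\xi\in\cD_{t,R}$. The
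solution $u$ is then defined for all data by Lemma \ref{LEM:Lip}, and
$V=g'(u)$ is bounded. We use \eqref{F}, \eqref{AB}, and \eqref{DF} with
$\Pi=\mathrm{Id}$. These remain valid: by Gronwall's inequality and dominated
convergence, $u\in C_tL^2$ is a $C^1$ function of any finite set of the $\xi_m$.
With $c_n=M^{2-d}a(\jb n/M)e^{-2it\jb n}$, the difference in the proposition
equals
\[
\sum_nc_nF_nF_{-n}
+2\sum_nc_n\Big(\xi_{-n}F_n-2\frac{\partial F_n}{\partial\bar\xi_{-n}}\Big)
+4\sum_nc_nB_{n,-n}=:\mathrm I+\mathrm{II}+\mathrm{III}.
\]
In what follows, $C_\xi$ denotes a finite constant depending on $\xi$.

\smallskip\noindent
\textbf{Step 1: Paralinearization.}
Almost surely, $\|P_M\xi\|_{L^2}\le C_\xi M^{d/2}$, so that
$z\in L^\infty_tB^\alpha_{2,\infty}$. Since $u$ is bounded, Moser's estimate
shows that $u\in L^\infty_tH^\sigma$, $\sigma\ge0$, implies
$u-z\in L^\infty_tH^{\sigma+1}$. By iteration,
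$u-z\in L^\infty_tH^{\alpha+1/2}$.

Let $U$ be a smooth function on $[0,t]\times\T^d$. Following Meyer \cite{Me}, we
set $u_K=\Pi_{2K}u-\Pi_Ku$ and write
\[
g(u)-Uu=g(\Pi_1u)-U\Pi_1u+\sum_K(m_K-U)u_K,\qquad
m_K=\int_0^1g'(\Pi_Ku+ru_K)\,dr .
\]
Fix an integer $\ell>\alpha$. Since $u$ is continuous, $\Pi_Ku\to u$ and
$K^{-i}\nabla^i\Pi_Ku\to0$ uniformly, for each $i\ge1$. Therefore
\[
\beta_K:=\sum_{i=0}^\ell K^{-i}\|\nabla^i(m_K-U)\|_{L^\infty_{t,x}}
\longrightarrow\|V-U\|_{L^\infty_{t,x}}.
\]
By the Leibniz rule,
$\|P_M((m_K-U)u_K)\|_{L^2}\le C_\xi\beta_KK^{-\alpha}\min(1,K/M)^\ell$. Summing
over $K$, and recalling the regularity of $u-z$, we obtain
\[
\limsup_{M\to\infty}M^\alpha\|P_M(g(u)-Uz)\|_{L^\infty_tL^2}
\le C_\xi\|V-U\|_{L^\infty_{t,x}} .
\]
Set $F^U_n=-i\jb n^s(Uz,\phi_n)_t$. As $s-\alpha=\frac d2-1$, it follows that
\begin{equation}\label{para}
\limsup_{M\to\infty}M^{1-\frac d2}\|P_M(F-F^U)\|_{L^2}
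\le C_\xi\|V-U\|_{L^\infty_{t,x}},
\end{equation}
with $C_\xi$ independent of $U$. In particular, taking $U=0$, we have
$\|P_MF\|_{L^2}\le C_\xi M^{\frac d2-1}$.

\smallskip\noindent
\textbf{Step 2: The term $\mathrm I$.}
Let $U$ be deterministic, and a trigonometric polynomial in $x$. For
$n\in\Delta_M$, the variable $F^U_n$ is a linear combination of the $\xi_m$ with
$|m-n|\les1$ and the $\bar\xi_m$ with $|m+n|\les1$. The coefficients of the
former are $O(M^{-1})$. Those of the latter are $O(M^{-2})$, by an integration by
parts in time. Thus $F^U_nF^U_{-n}$ has mean $O(M^{-3})$ and variance
$O(M^{-4})$, and it is independent of $F^U_{n'}F^U_{-n'}$ for all but $O(1)$
values of $n'$. Hence $\sum_nc_nF^U_nF^U_{-n}$ is $O(M^{-1})$ in $L^2(\mu_s)$,
and tends to zero almost surely. We let $U$ range over a countable dense subset
of $C([0,t]\times\T^d)$ and use \eqref{para}. This gives $\mathrm I\to0$.

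\smallskip\noindent
\textbf{Step 3: The term $\mathrm{II}$.}
Let $\Gamma(h)=\Gamma_0(M^{1-d}\|h\|_{L^2}^2)h$, where
$\Gamma_0\in C_c^\infty(\R)$ equals $1$ on $[0,1]$. This map has Lipschitz
constant $O(1)$ and is bounded by $CM^{(d-1)/2}$. Define $\mathrm{II}'$ by
replacing $P_MF$ with $\Gamma(P_MF)$ in $\mathrm{II}$. By Step 1,
$\mathrm{II}=\mathrm{II}'$ for large $M$.

Now $\mathrm{II}'$ is a Gaussian divergence in the variables $\xi_m$,
$m\in\Delta_M$. Recall from \cite[Section 1.3]{Nu} that
\[
\E|x\cdot X-\operatorname{div}X|^2\le\E|X|^2+\E\|\nabla X\|_{\fS_2}^2
\]
for a standard Gaussian vector $x$ and a bounded $C^1$ vector field $X=X(x)$ with
bounded derivative. For all data, we have $\|V\psi_m\|_{L^\infty_tL^2}\les1$.
Hence \eqref{DF} gives $\sum_{n\in\Delta_M}|\nabla_mF_n|^2\les M^{-2}$ for
$m\in\Delta_M$. Therefore
\[
\E|\mathrm{II}'|^2\les M^{4-2d}(M^{d-1}+M^{d-2})\les M^{-1},
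\]
and $\mathrm{II}\to0$ almost surely on $\cD_{t,R}$.

\smallskip\noindent
\textbf{Step 4: The term $\mathrm{III}$.}
We insert the expansion
\begin{equation}\label{exp}
\bar\psi_{-n}=\bar\phi_{-n}-\cI V\bar\phi_{-n}+\cI V(\bar\phi_{-n}-\bar\psi_{-n})
\end{equation}
into $B_{n,-n}=(2i\jb n)^{-1}(V\bar\psi_{-n},\phi_n)_t$. Note that, uniformly in
$k$,
\begin{equation}\label{sum}
\sum_{n\in\Delta_M}\jb{n+k}^{-r}\les M^{d-r},\qquad r=1,2 .
\end{equation}
By Gronwall's inequality,
$\|\psi_m-\phi_m\|_{L^\infty_tL^2}\les\|J^{-1}(V\phi_m)\|_{L^2_{t,x}}$. By
\eqref{sum}, the squares of these norms have sum $O(M^{d-2})$ over
$m\in\Delta_M$. Moreover,
\[
\big|(V\cI V(\bar\phi_{-n}-\bar\psi_{-n}),\phi_n)_t\big|
\les\|J^{-1}(V\phi_n)\|_{L^2_{t,x}}\|\psi_{-n}-\phi_{-n}\|_{L^\infty_tL^2}.
\]
Hence the last term in \eqref{exp} contributes $O(M^{-1})$ to $\mathrm{III}$.

For the second term, we have
$(V\cI V\bar\phi_{-n},\phi_n)_t=\sum_k\jb{n+k}^{-1}h_k(n)$, where
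\[
h_k(n)=\int_0^t\int_0^\tau\widehat V(\tau,-k)\widehat V(\tau',k)
\sin\big((\tau-\tau')\jb{n+k}\big)e^{i(\tau+\tau')\jb n}d\tau'd\tau .
\]
By \eqref{sum}, its contribution is $O(\sum_k\sup_{n\in\Delta_M}|h_k(n)|)$. We
have $|h_k(n)|\le\|\widehat V(\cdot,k)\|_{L^1_t}^2$, which is summable in $k$.
Also, $h_k(n)\to0$ as $|n|\to\infty$, by the Riemann-Lebesgue lemma on $\R^2$.
This contribution therefore tends to zero.

With $b(r)=a(r)/r$, the first term in \eqref{exp} contributes
\begin{equation}\label{main}
-2iM\int_0^t\widehat V(\tau,0)\,\mathcal K_M(2(t-\tau))\,d\tau,\qquad
\mathcal K_M(\lambda)=M^{-d}\sum_nb\Big(\frac{\jb n}M\Big)e^{-i\lambda\jb n}.
\end{equation}
We apply the Poisson summation formula, for $|\lambda|\le2t$. Each non-zero point
$x\in2\pi\Z^d$ contributes $O(M^{-(d-1)/2})$, by the decay of the Fourier
transform of the measure on the sphere. If $|x|\ge4t+1$, it contributes
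$O(|Mx|^{-d-1})$, by non-stationary phase. In the term $x=0$, we use $\jb y/M$ as
the radial variable. Since $d\ge4$, we obtain
\[
\mathcal K_M(\lambda)=\mathcal K(M\lambda)+O(M^{-3/2}),\qquad
\mathcal K(\lambda)=\int_{\R^d}b(|y|)e^{-i\lambda|y|}dy .
\]
The function $\mathcal K$ is Schwartz, with $\int_0^\infty\mathcal K=-ic_a$. As
$\widehat V(\cdot,0)$ is continuous, \eqref{main} tends to
$-c_a\widehat V(t,0)$. This proves the proposition.
\end{proof}

\section{The Wick ordered equation on $\T^2$}\label{SEC:Wick}

Let $d=2$ and $-\frac14<s\le0$. Fix $\gamma\in(|s|,\frac14)$ and $\delta>0$ with
$2\gamma+4\delta<\frac12$, and set
\[
\eps=\tfrac\delta4,\qquad\sigma=\tfrac12+2\delta,\qquad
\cV=W^{-\frac12+3\delta,4}(\T^2),\qquad\cZ=C^{-\gamma}+H^\sigma .
\]
In this section, $\Phi_N(t)$ is the flow of \eqref{trunc} with
$g(u)=u^3-3\sigma_Nu$. It is global by conservation of energy, and \eqref{F},
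\eqref{cov}, and Section \ref{SEC:lin} apply to it.

\subsection{The local theory}
We use an expansion around the linear solution as in \cite{OTh,OPT}, together
with a multilinear smoothing estimate in the spirit of \cite{GKO}. Products are
defined by continuous extension from smooth functions.

\begin{lemma}\label{LEM:prod}
We have
\begin{align}
\|J^{-\frac12+2\delta}UJ^{-\frac12}\|_{\fS_4}&\les\|U\|_{\cV},\label{p1}\\
\|Uh\|_{H^{\sigma-1}}&\les\|U\|_{\cV}\|h\|_{H^{1/2}},\label{p2}\\
\|Uh\|_{\cV}+\|Uh\|_{H^{\eps-1/4}}&\les\|U\|_{\cZ}\|h\|_{H^{1/2+\delta}}.\label{p3}
\end{align}
\end{lemma}

\begin{proof}
Interpolation between $\fS_2$ and $\fS_\infty$ gives
$\|UP_M\|_{\fS_4}\les M^{1/2}\|U\|_{L^4}$. In $P_MUP_{M'}$, we may replace $U$ by
$\Pi_{4K}U$, where $K=\max(M,M')$. Hence
\[
\|P_MUP_{M'}\|_{\fS_4}\les\min(M,M')^{\frac12}K^{\frac12-3\delta}\|U\|_{\cV}.
\]
The corresponding block of the operator in \eqref{p1} thus has norm
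$O(K^{-\delta}\|U\|_{\cV})$, which is summable. This proves \eqref{p1}, and
\eqref{p2} follows.

If $U\in H^\sigma$, the inequalities of Sobolev and H\"older give $Uh\in L^r$
with $\frac1r=\frac12-\frac{3\delta}2$, and $L^r\subset\cV\cap L^2$. If
$U\in C^{-\gamma}$, we use the standard paraproduct estimates
\cite[Chapter 2]{BCD}. The part of $Uh$ in which $h$ has the lower frequency lies
in $B^{-\gamma}_{4,\infty}$, since $h\in L^4$. The rest lies in
$H^{1/2-\gamma}\subset B^{-\gamma}_{4,\infty}$. As
$B^{-\gamma}_{4,\infty}\subset\cV\cap H^{\eps-1/4}$, this proves \eqref{p3}.
\end{proof}

Define
\[
Z_{1,N}=\Pi_Nz,\qquad Z_{2,N}=Z_{1,N}^2-\sigma_N,\qquad
Z_{3,N}=Z_{1,N}^3-3\sigma_NZ_{1,N},\qquad Y_N=\cI Z_{3,N}.
\]
We regard $\bZ_N=(Z_{1,N},Z_{2,N},(Y_N,\dt Y_N))$ as an element of
$\cX_T=C([-T,T];\cZ\times\cV\times\cH^\sigma)$.

\begin{lemma}\label{LEM:sto}
For every $T$, the sequence $\bZ_N$ converges in $\cX_T$, almost surely and in
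$L^p(\mu_s)$ for all $p<\infty$. Moreover,
$\sup_N\E\big[[Z_{2,N}]_\eps^2\big]<\infty$.
\end{lemma}

\begin{proof}
We first claim that, for any choice of signs,
\begin{equation}\label{nu}
\sum_{n+m=k}\frac{(\jb n\jb m)^{-2+2\gamma}}{\jb{\lambda\pm\jb n\pm\jb m}^2}
\les\jb k^{-2+2\gamma}\jb{|k|-|\lambda|}^{-1+2\gamma}.
\end{equation}
By decomposing into unit intervals, it suffices to prove this bound for the sum
of $(\jb n\jb m)^{-2+2\gamma}$ over $|\lambda\pm\jb n\pm\jb m|\le1$. The case
$k=0$ is immediate. Otherwise, we use \eqref{bip} in the variables $a=p-|k|$ and
$b=|k|-|q|$. Since $\min(r_1,r_2)=\frac12(a+b)$ and $\max(r_1,r_2)\ge\frac12|k|$,
the sum is bounded by
\[
C|k|^{-2+2\gamma}\iint\jb{a+b}^{-1+2\gamma}\frac{da\,db}{\sqrt{ab}},
\]
where one of $a,b\ge0$ is confined to within $O(1)$ of $||k|-|\lambda||$. As
$\gamma<\frac14$, we have
$\int_0^\infty a^{-1/2}\jb{a+b}^{-1+2\gamma}da\les\jb b^{-1/2+2\gamma}$, and
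\eqref{nu} follows.

By Wick's theorem, $\E|\widetilde{Z_{2,N}}(k,\lambda)|^2$ is bounded by a
constant times the sum over the signs of the left-hand side of \eqref{nu}. With
Lemma \ref{LEM:count}\,(ii), this gives
\begin{equation}\label{series}
\E\big[[Z_{2,N}]_\eps^2\big]
\les\sum_{k\in\Z^2}\jb k^{-\frac52+2\gamma+2\eps}
\sum_{j\in\Z}\jb{|k|-|j|}^{-\frac32+2\gamma}\les1 .
\end{equation}

Next, for $|s|<\gamma'<\gamma$, Wick's theorem gives
$\E|\widehat{Z_{i,N}}(\tau,k)|^2\les\jb k^{-2+2i\gamma'}$ for $i=1,2,3$. Applying
\eqref{nu} to two of the three frequencies in $Z_{3,N}$, we also find
\[
\E\Big|\int_0^\tau e^{i\tau'\jb k}\widehat{Z_{3,N}}(\tau',k)\,d\tau'\Big|^2
\les\sum_n\jb n^{-2+2\gamma}\jb{k-n}^{-2+2\gamma}\les\jb k^{-2+4\gamma}.
\]
These are bounds on the Fourier coefficients of spatially stationary processes in
Wiener chaoses of order at most three. They place $Z_{1,N}$, $Z_{2,N}$, and
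$(Y_N,\dt Y_N)$ in $C^{-\gamma}$, $C^{-2\gamma}\subset\cV$, and $\cH^\sigma$,
respectively, with room to spare, since $\sigma<1-2\gamma$. By interpolation, a
time increment gains a small power of its length, at the cost of a small loss of
regularity. The difference $\bZ_{2N}-\bZ_N$ gains a small power of $N^{-1}$,
since it involves a frequency of size $N$ and $|s|<\gamma$. The convergence now
follows from the Wiener chaos estimate, Sobolev's embedding, Kolmogorov's
criterion, and the Borel-Cantelli lemma.
\end{proof}

Let $\Sigma$ be the set of data in $\cH^{-1}$ for which $\bZ_N$ converges in
every $\cX_T$, and denote the limit by $\bZ=(Z_1,Z_2,(Y,\dt Y))$. Then
$\mu_s(\Sigma)=1$. For data in $\Sigma$, a \emph{solution} of \eqref{Wick} on
$[0,t]$ is a distributional solution $u=z+w$ with $w\in C([0,t];H^\sigma)$.
Equivalently,
\begin{equation}\label{weq}
w=-Y-\cI\cN(\bZ,w),\qquad\cN(\bZ,w)=(3Z_2+3Z_1w+w^2)w .
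\end{equation}
Let $\cD_t\subset\Sigma$ be the set of data with a solution on $[0,t]$, and let
$\Phi(t)$ be the solution map.

By Lemma \ref{LEM:prod}, $\cN$ is a bounded polynomial map from
$\cZ\times\cV\times H^\sigma$ to $H^{\sigma-1}$. Hence \eqref{weq} has a unique
local solution, and $\mu_s(\cD_t)\to1$ as $t\to0$. For the truncated flow,
$w_N=u-z$ solves
\begin{equation}\label{wN}
w_N=-\Pi Y_N-\cI\Pi\cN(\bZ_N,\Pi w_N).
\end{equation}
By Gronwall's inequality and a continuity argument,
$(w_N,\dt w_N)\to(w,\dt w)$ in $C_t\cH^\sigma$ at each point of $\cD_t$. In
particular, $\Phi_N(t)\to\Phi(t)$ on $\cD_t$.

The set $\Sigma$ is invariant under the linear flow. It is also invariant under
translations by $\cH^\sigma$. Indeed, adding a linear solution $h\in C_tH^\sigma$
to $z$ changes $(Z_1,Z_2,Y)$ into
\[
\big(Z_1+h,\ Z_2+2Z_1h+h^2,\ Y+\cI\cN(\bZ,h)\big),
\]
and likewise at the truncated level. The notion of solution therefore does not
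depend on the initial time, and $\Phi(t):\cD_t\to\cD_{-t}$ is a bijection with
inverse $\Phi(-t)$.

\subsection{Proof of Theorem \ref{THM:3}}
We drop the index $N$ from $w_N$, $Z_{i,N}$, and $\bZ_N$. The potential of
Section \ref{SEC:lin} is
\[
V=3\big((\Pi u)^2-\sigma_N\big)=3Z_2+3(2Z_1+\Pi w)\Pi w .
\]
Fix $R\ge1$, and a smooth function $\chi_0:\R\to[0,1]$ equal to $1$ on $[0,1]$
and to $0$ on $[2,\infty)$. Set
\[
\Theta_N=\int_0^t\big(\|J^{-\frac12+3\delta}V\|_{L^4}^4+\|w\|_{H^\sigma}^4\big)d\tau,
\qquad\chi=\chi_0(\Theta_N/R).
\]
Then $\chi$ is a smooth, translation invariant function of finitely many modes.
We claim that
\begin{equation}\label{claim}
\sup_N\E[\chi^2W_N]<\infty .
\end{equation}
The sequence $\Theta_N$ converges on $\cD_t$. Hence \eqref{claim} and Lemma
\ref{LEM:crit}, applied to $G=\{\xi\in\cD_t:\lim\Theta_N<R\}$ for every $R$, give
$\Phi(t)_*(\mu_s|_{\cD_t})\ll\mu_s$. The theorem then follows as in Section
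\ref{SEC:ent}.

To prove \eqref{claim}, we estimate the three terms in Lemma \ref{LEM:Gauss}. Let
$X=1+\|\bZ\|_{\cX_t}$, whose moments are bounded uniformly in $N$. All the
pointwise bounds below hold on $\{\Theta_N\le2R\}$, with constants depending on
$R$. They also provide the growth hypothesis of Lemma \ref{LEM:Gauss}.

\smallskip\noindent
\textbf{The term $\cQ$.}
By \eqref{wN} and Lemma \ref{LEM:prod},
\begin{equation}\label{wX}
\|(w,\dt w)\|_{C_t\cH^\sigma}\les X .
\end{equation}
By \eqref{p1}, $\kappa\les1$. By Lemma \ref{LEM:count}\,(ii) and \eqref{p3},
$[V]_\eps\les[Z_2]_\eps+X^2$. Proposition \ref{PROP:Q}, with $\beta=\eps$, now
gives
\begin{equation}\label{QD}
\cQ\le C\big([Z_2]_\eps+X^2\big)^2,\qquad D_M\les M^\eps\big([Z_2]_\eps+X^2\big).
\end{equation}
By Lemma \ref{LEM:sto}, $\E[\chi^2\cQ]\le C$.

\smallskip\noindent
\textbf{The terms $R_M$.}
Since $F=e^{itJ}J^s(Jw+i\dt w)(t)$, the bound \eqref{wX} gives
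$\|P_MF\|_{L^2}\les XM^{s+\frac12-2\delta}$. Let a dot denote the derivative with
respect to $\xi$ in the direction of a unit vector of $L^2$ with frequencies
$\jb m\ge L$. Then $\|\dot z\|_{C_tH^{1/2+\delta}}\les L^{-(s+\frac12-\delta)}$.
We have
\[
\dot w=-\cI\bV(\dot z+\dot w),\qquad\dot V=6\,\Pi u\cdot\Pi(\dot z+\dot w).
\]
Since $\|V\|_{L^1_t\cV}\les1$, it follows from \eqref{p2}, Gronwall's inequality,
and \eqref{p3} that
\[
\|\dot w\|_{C_tH^\sigma}+\|\dot V\|_{C_t\cV}\les XL^{-(s+\frac12-\delta)} .
\]
The same bound therefore holds for $|\dot\chi|$. Taking $L=M^\theta/2$ and
recalling that $(1-\theta)(2s+1)\le\eps$, we obtain
$R_M\les X^2M^{-\delta+\eps/2}$. In view of \eqref{QD} and $\eps=\delta/4$, the
sum $\sum_M\E[R_M(1+R_M+D_M)]$ is bounded.

\smallskip\noindent
\textbf{The conditional expectations.}
The term $n=0$ is bounded by \eqref{wX}. For $n\ne0$, the derivative $\partial^i$
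multiplies each coefficient in the chaos expansion of $\bZ$ by a number of
modulus at most $(3L_n)^i$. The proof of Lemma \ref{LEM:sto} thus shows that
\[
X_\ell=1+\sum_{i=0}^\ell L_n^{-i}\|\partial^i\bZ\|_{\cX_t}
\]
has moments bounded uniformly in $n$ and $N$. Differentiating \eqref{wN}, we get
\[
\partial^\ell w=-\Pi\partial^\ell Y_N-\cI\bV\partial^\ell w-\cI\Pi h_\ell .
\]
Here $h_\ell$ is a linear combination of the multilinear terms of $\cN$,
evaluated on derivatives of $Z_1$, $Z_2$, and $\Pi w$ of total order $\ell$, with
fewer than $\ell$ derivatives on each factor $\Pi w$. By Lemma \ref{LEM:prod},
Gronwall's inequality, and induction starting from \eqref{wX}, we have
\[
\|\partial^\ell(w,\dt w)\|_{C_t\cH^\sigma}+\|\partial^\ell V\|_{C_t\cV}
\les L_n^\ell X_\ell^{C_\ell}.
\]
Since $\Theta_N$ is a bounded quartic form in $(V,w)$, it follows that
$|\partial^\ell(\chi F_n)|\les\jb nL_n^\ell X_\ell^{C'_\ell}$. By \eqref{transl},
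\[
\E\big|\E_n[\chi F_n]\big|^2\les_\ell\jb n^{2-2\ell(1-\theta)},
\]
which is summable for large $\ell$. This proves \eqref{claim}, and with it
Theorem \ref{THM:3}. \qed

\end{document}
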